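\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\def\blob{\quad\rule{5pt}{5pt}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\H{\mathcal{H}}
\def\la{\langle}
\def\ra{\rangle}
\def\ep{\varepsilon}
\def\om{\omega}
\def\vp{\varphi}
\def\ddb{i\partial\bar\partial}
\def\Ric{\mathrm{Ric}}
\def\Vol{\mathrm{Vol}}
\newcommand{\rem}{\medskip\noindent\emph{Remark:} }
\newcommand{\pf}{\medskip\noindent{\sc Proof}: }

\begin{document}

\begin{center}
{\bf\Large On Lieb's conjecture for the Wehrl entropy\\[.5ex]
on K\"ahler manifolds of positive Ricci curvature}\\[1.5em]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Lieb's lower bound on the Wehrl entropy is proved, with no symmetry assumed,
on every compact K\"ahler manifold whose Ricci curvature is at least that of
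complex projective space. It holds for all convex functionals and in all
degrees, and equality singles out the coherent states of projective space.
The proof rests on one sharp inequality for the level sets of
quasi-plurisubharmonic functions. The same inequality shows that no
K-semistable Fano manifold has more anticanonical sections than projective
space, in any degree, and it proves the complex S-inequality for Gaussian
measure.
\end{abstract}

\section{Introduction}

A family of coherent states turns a density matrix into a probability density
on phase space, its Husimi function $Q$. Wehrl \cite{W} studied the Shannon
entropy of $Q$ and asked whether it is smallest for the coherent states
themselves. Lieb \cite{L} proved this when the phase space is flat, and
conjectured it when the phase space is the sphere of a quantum spin. Schupp
\cite{S} settled spin $1$ and spin $3/2$, as well as the integer moments of $Q$
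for all spin, and Bodmann \cite{Bo} found an asymptotically sharp bound. The
conjecture is the case $n=1$, $\Phi(x)=x\ln x$ of the following result
\cite{LS1,LS2}.

\begin{thm}[\rm Lieb, Solovej]\label{LS}
Let $\Phi$ be convex. Among all states in a symmetric representation of
$SU(n+1)$, the integral of $\Phi(Q)$ over the phase space $\CP^n$ is largest
for coherent states.
\end{thm}

The cases of equality were found in \cite{F,KNOT,NRT}. Recently H.~Zhang
\cite{HZ} treated the entropy and the powers of $Q$ for all irreducible
representations of compact connected semisimple Lie groups. The proofs in
\cite{LS1,LS2,HZ} depend on a transitive symmetry group. Another line of proof
\cite{NT,K,F,KNOT} starts from the isoperimetric inequality. It needs no group,
but for $n\ge2$ it does not give theorem~\ref{LS}, since large balls in $\CP^n$
are not isoperimetric.

Lieb turned to spins in order to understand why Wehrl's inequality holds, and
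Schupp remarked on how hard a reason is to find. Here we show that a lower
bound on the Ricci curvature is reason enough. Let $(X,\om)$ be a compact
K\"ahler manifold of complex dimension $n$, with normalized volume $\mu$, and
suppose that
\begin{equation}\label{ric}
\Ric(\om)\ \ge\ (n+1)\,\om .
\end{equation}
The Fubini--Study metric of $\CP^n$ satisfies this with equality. We prove that
\emph{no Husimi function on $X$ is more concentrated than that of a coherent
state of the same degree on $\CP^n$} (theorem~\ref{main}). The manifold need not
have any continuous symmetry, and the degree can be any positive real number.

The key is the following inequality. For every $\om$-plurisubharmonic function
$\vp$ and every real $t$,
\begin{equation}\label{key}
\mu\{\vp>t\}^{\,1+\frac1n}\ \ge\ \int_X\Big(1-e^{-(n+1)(\vp-t)}\Big)_+\,d\mu .
\end{equation}
For coherent states on $\CP^n$ it is an identity at every level $t$. It takes
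the place of the isoperimetric inequality. For $n=1$ our entropy bound can also
be obtained from \cite{KNOT} and the L\'evy--Gromov theorem, but in higher
dimension that route leads to the round sphere and not to $\CP^n$.

Inequality (\ref{key}) has two consequences outside the theory of coherent
states. Fujita \cite{Fu} proved that $\CP^n$ has the largest volume among
K-semistable Fano manifolds, and K.~Zhang \cite{KZ} proved the corresponding
volume bound under (\ref{ric}). Their theorems concern the leading coefficient
of the Hilbert function. We obtain the sharp bound in every degree, and even
pointwise for the Bergman kernel (corollary~\ref{count}). The second
consequence is the complex analog, conjectured in \cite{T,NaT}, of the
S-inequality of Lata\l a and Oleszkiewicz \cite{LO}. Among convex sets in $\C^m$
that are invariant under multiplication by phases and have a given Gaussian
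measure, the measure of a cylinder grows most slowly under dilation
(corollary~\ref{gauss}). Tkocz \cite{T} proved this as long as the measure stays
below a constant $c>0.64$, and Nayar and Tkocz \cite{NaT} proved it for
unconditional sets.

To prove (\ref{key}) we minimize a smoothed version of its deficit over the
sections of a high power of a line bundle. The Euler--Lagrange equation says
that a certain multiple of the minimizer is orthogonal to all holomorphic
sections. H\"ormander's estimate then bounds the second variation in the one
direction that is available without any symmetry, namely multiplication of the
section by a constant. This bound rules out a negative minimum.

Several ingredients come from earlier work. Second variations at an optimizer
are the method of \cite{FL,HZ}, where they are taken in directions supplied by a
group. The concavity argument is modeled on the one for isoperimetric profiles
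\cite{BP}. H\"ormander's estimate is used as a variance inequality in
\cite{Be,Co}. Lemma~\ref{flux} is the integration by parts behind \cite{Ca,NT}.
To our knowledge, the use of H\"ormander's estimate at a critical point of a
Wehrl-type functional is new, and so is (\ref{key}), even on $\CP^n$ for
$n\ge2$.

\section{Coherent states on K\"ahler manifolds}

Throughout, $X$ is compact and connected, $n\ge1$, and
\[
m=n+1,\qquad d\mu=\om^n\Big/\!\int_X\om^n .
\]
Locally $\om=i\sum g_{a\bar b}\,dz_a\wedge d\bar z_b$ and
$\Ric=-\ddb\ln\det g$. We write $\Delta=g^{a\bar b}\partial_a\partial_{\bar b}$
and $|\partial u|^2=g^{a\bar b}u_au_{\bar b}$, so that
$\int u\Delta u\,d\mu=-\int|\partial u|^2d\mu$ for real $u$. The Fubini--Study
form is $\ddb\ln|z|^2$. A function $\vp\not\equiv-\infty$ is
\emph{$\om$-plurisubharmonic} ($\om$-psh) if it is locally the sum of a smooth
function and a plurisubharmonic function, and $\om+\ddb\vp\ge0$. Such a function
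is bounded above, and its supremum equals its essential supremum.

Let $L$ be a Hermitian holomorphic line bundle. Its curvature is
$-\ddb\ln|e|^2$, where $e$ is a local holomorphic frame. The Hilbert space of
states is $H^0(X,L)$, with the inner product of $L^2(\mu)$. Evaluation at
$x\in X$ is represented by a vector $|x\ra$, defined up to a phase. These are
the (unnormalized) coherent states of $X$ \cite{R}, and they satisfy
$\int|x\ra\la x|\,d\mu={\bf 1}$. A density matrix
$\rho=\sum|f_i\ra\la f_i|$ has the Husimi function
\begin{equation}
Q(x)=\la x|\rho|x\ra=\sum_i|f_i(x)|^2,\qquad \int_XQ\,d\mu=1 .
\end{equation}
If the curvature of $L$ is at most $k\om$, with $k>0$, then $\vp=k^{-1}\ln Q$ is
$\om$-psh. We therefore consider all probability densities of the form
\begin{equation}\label{gibbs}
Q=e^{s\vp}\Big/\!\int_X e^{s\vp}d\mu,\qquad \vp\ \mbox{$\om$-psh},\quad s>0 .
\end{equation}
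This extends the picture of \cite{S}, in which $Q$ is the Gibbs state of a
particle on the sphere in the field of point sources. The sources are now the
positive current $\om+\ddb\vp$, and $s$ is the inverse temperature.

On $\CP^n$ a coherent state corresponds to $\vp=\ln p$, where
$p=|z_0|^2/|z|^2$. The function $p$ has the distribution
\begin{equation}
d\mu_0(p)=n(1-p)^{n-1}dp,\qquad 0\le p\le1,
\end{equation}
and for $s>-1$ its moments are
\begin{equation}\label{ds}
\int_0^1p^s\,d\mu_0=\frac1{d_s},\qquad
d_s=\binom{n+s}{n}=\prod_{i=1}^n\Big(1+\frac si\Big).
\end{equation}
The coherent Husimi function of degree $s$ is thus $d_sp^s$. Our main result is:

\begin{thm}\label{main}
Let $(X,\om)$ satisfy (\ref{ric}), and let $Q$ be given by (\ref{gibbs}). Then
for every continuous convex function $\Phi$ on $[0,\infty)$,
\begin{equation}\label{conv}
\int_X\Phi(Q)\,d\mu\ \le\ \int_0^1\Phi(d_s\,p^s)\,d\mu_0(p).
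\end{equation}
If $\Phi$ is strictly convex, equality holds if and only if $(X,\om)$ is
biholomorphically isometric to $\CP^n$ with the Fubini--Study metric, in such a
way that $\vp=\ln p+\mathrm{const}$.
\end{thm}

\rem Take $\Phi(x)=x\ln x$ and differentiate (\ref{ds}) in $s$. If the curvature
of $L$ is at most $k\om$, every density matrix on $H^0(X,L)$ then satisfies
\begin{equation}\label{wehrl}
S_W(\rho):=-\int_XQ\ln\frac{Q}{d_k}\,d\mu\ \ge\ \sum_{i=1}^n\frac k{k+i}.
\end{equation}
For $n=1$ and $k=2j$ the right side is Lieb's $2j/(2j+1)$. Power functions give
\begin{equation}\label{holder}
\Big(d_{s'}\int_Xe^{s'\vp}d\mu\Big)^{1/s'}\le
\Big(d_{s}\int_Xe^{s\vp}d\mu\Big)^{1/s},\qquad 0<s<s' .
\end{equation}
On the sphere this contains the inequality that is proved in \cite{S} for
integer $s'/s$.

\section{Proof of Lieb's conjecture for positive Ricci curvature}

We first prove an approximate form of (\ref{key}) for sections of a fixed line
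bundle, with an error that depends only on the degree. We then let the degree
tend to infinity, and finally deduce theorem~\ref{main}. Condition (\ref{ric})
is assumed from now on.

Let $L$ have curvature exactly $k\om$, with $k\ge2m$. Put
\[
\eta=\tfrac k2\,\om,\qquad \ep=\frac{2m}k\le1,\qquad C=(1+\ep)(2+\ep)\le6 .
\]
Then $L$ has curvature $2\eta$, and $\Ric\ge\ep\eta$. Fix $d\ge1$ and let
$\H=H^0(X,L)^{\oplus d}$. For $f=(f_1,\dots,f_d)\in\H$ define the following
functions on $X$:
\begin{equation}
r=|f|=\Big(\sum|f_i|^2\Big)^{1/2},\qquad y=\frac r{1+r},\qquad
w=y^2(1-y)^\ep=\frac{r^2}{(1+r)^{2+\ep}} .
\end{equation}
Where $r>0$ we also put $q=|\partial\ln r|^2_\eta$, the norm being taken in the
metric $\eta$. The functions
\begin{align}
A(r)&=1-(1+\ep y)(1-y)^\ep,\\
B(r)&=1-\big(1+(1+\ep)y\big)(1-y)^{1+\ep}
\end{align}
increase from $0$ to $1$. With $D=r\,d/dr$ we have
\begin{equation}\label{der}
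\begin{aligned}
Dy&=y(1-y), & Dw&=w\big(2-(2+\ep)y\big),\\
DA&=\ep(1+\ep)\,w,\qquad & DB&=C\,w(1-y).
\end{aligned}
\end{equation}
The two sides of (\ref{key}) will arise as limits of
\begin{equation}
U(f)=\int A(|f|)\,d\mu,\qquad V(f)=\int B(|f|)\,d\mu .
\end{equation}
Both are $C^1$ functions on $\H$, because $A'(r)/r$ and $B'(r)/r$ are continuous
on $[0,\infty)$.

\begin{lemma}\label{flux}
For every $f\ne0$ in $\H$,
\begin{equation}
C\int w(1-y)\,q\,d\mu\ \le\ n\,V(f).
\end{equation}
\end{lemma}

\pf For $\kappa>0$ let $t_\kappa=\frac12\ln(r^2+\kappa)$. Locally
$r^2=e^{-\psi}\sum|F_i|^2$, with $F_i$ holomorphic and $\ddb\psi=2\eta$. Since
$\ln(\sum|F_i|^2+\kappa e^\psi)$ is plurisubharmonic, $\ddb t_\kappa\ge-\eta$.
Hence $\Delta_\eta t_\kappa\ge-n$. The function $b(t)=B(e^t)$ is positive and
increasing, and
\[
\int b'(t_\kappa)\,|\partial t_\kappa|_\eta^2\,d\mu
=-\int b(t_\kappa)\,\Delta_\eta t_\kappa\,d\mu\le n\int b(t_\kappa)\,d\mu .
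\]
Let $\kappa\to0$, and use Fatou's lemma and (\ref{der}).$\blob$

\medskip
The curvature assumption is used in the next lemma, through H\"ormander's
estimate \cite{H,D} in the following form. Let $\Omega\subset X$ be a Stein open
set, let $\psi$ be smooth on $\Omega$, and suppose that
\[
2\eta+\Ric+\ddb\psi\ \ge\ \Theta
\]
for a smooth positive $(1,1)$-form $\Theta$ on $\Omega$. Then for every smooth
$\bar\partial$-closed $L$-valued $(0,1)$-form $\alpha$ on $\Omega$ there is a
solution of $\bar\partial u=\alpha$ with
\begin{equation}\label{hor}
\int_\Omega|u|^2e^{-\psi}d\mu\ \le\ \int_\Omega|\alpha|^2_\Theta\,e^{-\psi}d\mu ,
\end{equation}
provided the right side is finite. (This is the estimate for $(n,1)$-forms with
values in $L\otimes K_X^{-1}$.)

\begin{lemma}\label{var}
Let $f\ne0$ in $\H$, let $c$ be real, and suppose that
\begin{equation}\label{orth}
\int(y-c)\,\la f,g\ra\,(1+r)^{-2-\ep}\,d\mu=0\qquad\mbox{for all }g\in\H .
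\end{equation}
Then
\begin{equation}\label{J}
\int w\,y(1-y)\,d\mu-(2+\ep)\int w\,(y-c)^2\,d\mu\ \ge\
J:=\int\frac{w\,y(1-y)}{1+yq}\,d\mu .
\end{equation}
\end{lemma}

\pf We may assume $f_1\not\equiv0$. As $L$ is positive, $\Omega=\{f_1\ne0\}$ is
Stein. On $\Omega$ the function $t=\ln r$ is smooth and $\ddb t\ge-\eta$. Take
$\psi=(2+\ep)\ln(1+r)$. We have
\[
\ddb\ln(1+e^t)=y\,\ddb t+y(1-y)\,i\partial t\wedge\bar\partial t ,
\]
and $2\eta+\Ric\ge(2+\ep)\eta$. So (\ref{hor}) holds with
\[
\Theta=(2+\ep)(1-y)\big(\eta+y\,i\partial t\wedge\bar\partial t\big),
\qquad
|\bar\partial t|^2_\Theta=\frac1{(2+\ep)(1-y)}\,\frac q{1+yq}.
\]
Let $v=(y-c)f$, so that $\bar\partial v=y(1-y)\,\bar\partial t\otimes f$. Solve
$\bar\partial u=\bar\partial v$ one component at a time. As $r^2e^{-\psi}=w$,
we get
\[
\int|u|^2e^{-\psi}d\mu\ \le\ \frac1{2+\ep}\int w\,y(1-y)\,\frac{yq}{1+yq}\,d\mu
\ <\ \infty .
\]
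The difference $v-u$ is holomorphic on $\Omega$. It is square integrable, since
$\psi$ is bounded, so it extends across the divisor $\{f_1=0\}$ to an element of
$\H$. By (\ref{orth}), $v$ is orthogonal to this element in
$L^2(e^{-\psi}\mu)$. Therefore
\[
\int w(y-c)^2d\mu=\int|v|^2e^{-\psi}d\mu\le\int|u|^2e^{-\psi}d\mu .
\]
Writing $yq/(1+yq)=1-1/(1+yq)$ gives (\ref{J}).$\blob$

\begin{thm}\label{finite}
Let $\beta=n/m$ and $\delta=(12\ep)^{1/(1+\beta)}$. For every $f\in\H$,
\begin{equation}\label{fin}
V(f)\ \ge\ \big(U(f)+\delta\big)^\beta-\delta^\beta .
\end{equation}
\end{thm}

\rem The error $\delta$ depends only on $n$ and $k$. It does not depend on $X$,
on $d$ or on $f$, and it tends to zero as $k\to\infty$.

\pf Put $F(u)=(u+\delta)^\beta-\delta^\beta$. Then $F(0)=0$ and $F\le1$ on
$[0,1]$. Moreover
\begin{equation}\label{F}
0<F'\le\delta^{\beta-1},\qquad F''<0,\qquad
\frac{F'(u)^2}{-F''(u)}=n(u+\delta)^\beta .
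\end{equation}
Suppose that $V-F(U)$ is negative somewhere on $\H$.

\emph{There is a minimizer.} Let $\|f^{(j)}\|\to\infty$. Along a subsequence,
$f^{(j)}/\|f^{(j)}\|$ converges to a nonzero element of the finite dimensional
space $\H$. The limit is nonzero almost everywhere, so $|f^{(j)}|\to\infty$
almost everywhere and $V(f^{(j)})\to1$. Thus $V-F(U)$ has nonnegative lower
limit at infinity. It attains its negative minimum at some $f$, and $f\ne0$.
Below, $F'$ and $F''$ are evaluated at $U=U(f)$.

\emph{First variation.} Define the real number $c$ by
\[
C(1-y)-\ep(1+\ep)F'=C(c-y).
\]
By (\ref{der}), the derivative of $V-F(U)$ at $f$ in the direction $g\in\H$ is
\[
C\int(c-y)\,\mathrm{Re}\la f,g\ra\,(1+r)^{-2-\ep}\,d\mu .
\]
It vanishes for $g$ and for $ig$, so (\ref{orth}) holds. The choice $g=f$ gives
\begin{equation}\label{mean}
\int w\,(c-y)\,d\mu=0 .
\end{equation}

\emph{Second variation.} Let a dot denote the derivative at $\tau=0$ along the
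curve $e^\tau f$. It acts on the integrands as $D$. Hence
\begin{equation}\label{dots}
0<\dot U=\ep(1+\ep)\int w\,d\mu\le2\ep,\qquad
\dot V=C\int w(1-y)\,d\mu=F'\dot U .
\end{equation}
Using (\ref{der}), then (\ref{mean}), and then lemma~\ref{var}, we find
\begin{align*}
\ddot V-F'\ddot U&=C\int D\big[w(c-y)\big]\,d\mu\\
&=C\int w\Big[\big(2-(2+\ep)y\big)(c-y)-y(1-y)\Big]d\mu\\
&=C\int w\Big[(2+\ep)(y-c)^2-y(1-y)\Big]d\mu\ \le\ -CJ .
\end{align*}
At a minimum, $\ddot V-F'\ddot U-F''\dot U^2\ge0$. Consequently
\begin{equation}\label{upper}
CJ\ \le\ -F''\,\dot U^2 .
\end{equation}

\emph{A lower bound for $J$.} By the Schwarz inequality,
\[
\dot V^2\ \le\ CJ\cdot C\int w(1-y)\Big(q+\frac1y\Big)d\mu .
\]
By lemma~\ref{flux}, the term with $q$ is at most $nV$. The other term is
\[
C\int y(1-y)^{1+\ep}d\mu\ \le\ C\Big(\int y^2(1-y)^{1+\ep}d\mu\Big)^{1/2}
=\big(C\dot V\big)^{1/2}.
\]
By (\ref{F}) and (\ref{dots}),
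$C\dot V\le12\ep\,\delta^{\beta-1}=\delta^{2\beta}$. Hence
\begin{equation}\label{lower}
F'^2\,\dot U^2=\dot V^2\ \le\ CJ\,\big(nV+\delta^\beta\big).
\end{equation}

Together, (\ref{upper}), (\ref{lower}) and (\ref{F}) give
$n(U+\delta)^\beta\le nV+\delta^\beta$. It follows that $V\ge F(U)$ at the
minimizer, a contradiction.$\blob$

\begin{thm}\label{level}
Inequality (\ref{key}) holds for every $\om$-psh function $\vp$ and every real
$t$.
\end{thm}

\pf Adding a constant to $\vp$, we may take $t=0$. It is enough to show that
\begin{equation}\label{closed}
\mu\{\vp\ge0\}\ \ge\ \Big(\int\big(1-e^{-m\vp}\big)_+\,d\mu\Big)^\beta .
\end{equation}
Indeed, (\ref{key}) follows on applying (\ref{closed}) to $\vp-t'$ and letting
$t'\downarrow0$. Note also that (\ref{closed}) is preserved in the limit when
the functions converge pointwise, are uniformly bounded above, and the measures
converge in total variation. The reason is that the indicator function of
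$[0,\infty)$ is upper semicontinuous.

Suppose first that $\vp$ is smooth, that $\om+\ddb\vp>0$, and that $k_0\om$ is
the curvature of a line bundle $L_0$ for some $k_0>0$. The metric
$|\cdot|^2e^{-k_0\vp}$ on $L_0$ has positive curvature. Let $f^{(N)}$ be the
tuple formed by an orthonormal basis of $H^0(X,L_0^N)$ for the $N$th power of
this metric. Measure its length $r=|f^{(N)}|$ in the original metric, and put
$k=Nk_0$. By Tian's theorem on the Bergman kernel \cite{Ti2},
\[
\vp_N:=\tfrac2k\ln r\ \longrightarrow\ \vp\qquad\mbox{uniformly as }N\to\infty .
\]
Apply theorem~\ref{finite} to $L=L_0^N$ and $f^{(N)}$. We have $\ep\to0$,
$\delta\to0$ and $r^\ep=e^{m\vp_N}$. The quantity $(1-y)^\ep=(1+r)^{-\ep}$ lies
between $2^{-\ep}\min(1,r^{-\ep})$ and $\min(1,r^{-\ep})$, so
\[
A(r)\ \longrightarrow\ \big(1-e^{-m\vp}\big)_+ .
\]
Also $B(r)\le1$ everywhere, and $B(r)\to0$ wherever $\vp<0$. In the limit,
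(\ref{fin}) gives (\ref{closed}).

Next let $\om$ be arbitrary and let $\vp$ be smooth and $\om$-psh. By
(\ref{ric}) and Kodaira's vanishing theorem, $H^{0,2}(X)=0$. Thus every class in
$H^2(X,\mathbb R)$ is represented by a closed real $(1,1)$-form. For
$0<\theta<1$ we can therefore find K\"ahler forms $\om'$, arbitrarily close to
$\theta\om$ in $C^2$, with $[\om']/2\pi$ rational. Since
$\Ric(\theta\om)=\Ric(\om)>m\theta\om$, we can arrange that
\[
\Ric(\om')\ge m\om',\qquad \om'>\theta^2\om .
\]
A multiple of $\om'$ is the curvature of a line bundle, and
$\om'+\ddb(\theta^2\vp)>0$. The first step applies to $\om'$ and $\theta^2\vp$.
Now let $\theta\to1$ and $\om'\to\om$.

Finally, every $\om$-psh function on a compact K\"ahler manifold is a decreasing
limit of smooth $\om$-psh functions \cite{BK}. This gives (\ref{closed}) in
general.$\blob$

\medskip
To compare $\vp$ with a coherent state, put $h=e^\vp$, and for $R>0$ let
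\begin{equation}\label{WG}
\begin{aligned}
W(R)&=\mu\{h>1/R\},\\
G(R)&=\int\big(R^m-h^{-m}\big)_+\,d\mu=\int_0^Rm\,x^n\,W(x)\,dx .
\end{aligned}
\end{equation}
For the function $h=p/a$ on $\CP^n$, where $a>0$, these are
\begin{equation}
W_a(R)=(1-a/R)_+^n,\qquad G_a(R)=(R-a)_+^m .
\end{equation}

\begin{lemma}\label{cross}
For every $a>0$ there is an $R_*\in(0,\infty]$ such that
\begin{equation}
\begin{aligned}
&G\le G_a &&\mbox{on }(0,R_*),\\
&G\ge G_a\ \mbox{ and }\ W\ge W_a\quad&&\mbox{on }(R_*,\infty).
\end{aligned}
\end{equation}
If $a=1/\sup h$, then $W\ge W_a$ everywhere.
\end{lemma}

\pf Let $\ell=G^{1/m}$ and $R_1=1/\sup h$. The function $\ell$ is continuous and
vanishes on $(0,R_1]$. On $(R_1,\infty)$ it is positive and locally Lipschitz.
Theorem~\ref{level} with $t=-\ln R$ says that
\begin{equation}\label{Well}
W(R)\ \ge\ \big(\ell(R)/R\big)^n .
\end{equation}
By (\ref{WG}), $\ell'=R^nW/\ell^n\ge1$ almost everywhere on $(R_1,\infty)$. So
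$\ell(R)-R$ is nondecreasing there. Let $R_*$ be the infimum of those $R>R_1$
for which $\ell(R)\ge R-a$, with $R_*=\infty$ if there are none. Then
$\ell\le(R-a)_+$ below $R_*$, and $\ell\ge(R-a)_+$ above $R_*$. Together with
(\ref{Well}) this proves the first claim. If $a=R_1$, then $R_*=R_1$, and $W_a$
vanishes on $(0,R_1]$.$\blob$

\medskip\noindent{\sc Proof of theorem~\ref{main}}: Add a constant to $\vp$ so
that $\int h^sd\mu=1/d_s$. Then $Q=d_sh^s$. We use lemma~\ref{cross} with $a=1$,
and write $W_1$, $G_1$ for the comparison functions. Consider
\begin{align*}
E(R)&=\int\big(h^s-R^{-s}\big)_+d\mu-\int\big(p^s-R^{-s}\big)_+d\mu_0\\
&=\int_0^Rs\,x^{-s-1}\,(W-W_1)(x)\,dx .
\end{align*}
The integrand vanishes near $x=0$. By (\ref{WG}) and partial integration,
\[
E(R)=\frac sm\,R^{-s-m}(G-G_1)(R)
+\frac{s(s+m)}m\int_0^Rx^{-s-m-1}(G-G_1)(x)\,dx .
\]
Hence $E\le0$ on $(0,R_*)$. On $(R_*,\infty)$ the function $E$ is
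nondecreasing, and by our normalization it tends to $0$ at infinity. So $E\le0$
everywhere.

This is (\ref{conv}) for the functions $\Phi(x)=(x-u)_+$, $u>0$. Affine
functions give equality. On a bounded interval, every continuous convex function
is a uniform limit of affine functions plus positive combinations of the
$(x-u)_+$. Since $Q$ is bounded, (\ref{conv}) follows.

Now let $\Phi$ be strictly convex and suppose that equality holds. For a compact
interval $I\subset(0,\infty)$, write $\Phi$ as the sum of
$\int_I(x-u)_+\,\Phi''(du)$ and a convex function. Equality must hold for both
parts. The measure $\Phi''$ has full support and $E$ is continuous, so
$E\equiv0$. Thus $h$ has the same distribution as $p$. In particular
\[
\sup h=1,\qquad \int h\,d\mu=\frac1m,\qquad \int h^2d\mu=\frac2{m(m+1)} .
\]
For smooth $\om$-psh functions $\vp_j\downarrow\vp$ and $h_j=e^{\vp_j}$ we have
\[
2\int|\partial h_j|^2d\mu=-\int h_j^2\,\Delta\vp_j\,d\mu\le n\int h_j^2\,d\mu .
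\]
So $h$ lies in the Sobolev space $H^1$, and
\begin{equation}\label{eig}
\int|\partial h|^2d\mu\ \le\ \frac n{m(m+1)}
=m\int\Big(h-\frac1m\Big)^2d\mu .
\end{equation}
Bochner's formula for a real function $u$ reads
\[
\int(\Delta u)^2d\mu=\int\Big(|\nabla^{2,0}u|^2+\Ric(\partial u,\partial u)\Big)d\mu .
\]
It shows that the first nonzero eigenvalue of $-\Delta$ is at least $m$, and
that eigenfunctions with eigenvalue $m$ have $\nabla^{2,0}u=0$. By (\ref{eig}),
$h-1/m$ is such an eigenfunction. An $\om$-psh function is determined by its
values almost everywhere, so $h$ itself is smooth, and $\Delta h=1-mh$.

At a point where $h=1$ we have $\ddb h=\ddb\vp\ge-\om$ and $\Delta h=-n$. Hence
$\ddb h=-\om$ there, and $h=1-|z|^2+o(|z|^2)$ in normal coordinates centered at
that point. The function $p$ has the same expansion on $\CP^n$. Therefore
\[
u^n=\mu\{h>1-u\}\ \ge\ \big(1+o(1)\big)\,u^n\,\frac{\Vol(\CP^n)}{\Vol(X)}
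\qquad(u\to0),
\]
and so $\Vol(X)\ge\Vol(\CP^n)$. By K.~Zhang's theorem \cite{KZ}, a compact
K\"ahler manifold that satisfies (\ref{ric}) has at most the volume of $\CP^n$,
with equality only if it is biholomorphically isometric to $\CP^n$. On $\CP^n$,
a constant plus a first eigenfunction has the form $\la z,Mz\ra/|z|^2$ with $M$
Hermitian. In our case $M\ge0$, $\mathrm{tr}\,M=m\int h\,d\mu=1$, and
$\|M\|=\sup h=1$. So $M$ is a projector of rank one, and $h=p$ after a unitary
change of coordinates. The converse is clear.$\blob$

\section{Higher moments and Gaussian measure}

As $s'\to\infty$, inequality (\ref{holder}) becomes a pointwise bound. This
bound, and more, can be read off from the last statement of lemma~\ref{cross}.

\begin{cor}[\rm distribution function]\label{tail}
Every $\om$-psh function satisfies
\begin{equation}\label{dom}
\mu\{\vp>\sup\vp-t\}\ \ge\ (1-e^{-t})^n,\qquad t>0 .
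\end{equation}
Consequently $e^{s\sup\vp}\le d_s\int e^{s\vp}d\mu$ for $s>0$, and for
$0<\alpha<1$
\begin{equation}\label{alpha}
\int_Xe^{-\alpha(\vp-\sup\vp)}d\mu\ \le\ \prod_{i=1}^n\frac i{i-\alpha}.
\end{equation}
\end{cor}

\rem Estimate (\ref{alpha}) is the one that defines Tian's $\alpha$-invariant
\cite{Ti1}. The range of exponents agrees with the bound of Fujita and Odaka
\cite{FO}. The constant is the best possible one, since $\CP^n$ attains it.

\pf Inequality (\ref{dom}) is $W\ge W_a$ for $a=1/\sup h$. It says that
$h/\sup h$ is stochastically larger than $p$. Integrate $x^s$ and $x^{-\alpha}$,
and use (\ref{ds}).$\blob$

\begin{cor}[\rm number of states]\label{count}
If $L$ has a metric with curvature at most $k\om$, $k>0$, then
\begin{equation}\label{dim}
\la x|x\ra\le\binom{n+k}n\quad\mbox{for all }x\in X,\qquad
\dim H^0(X,L)\le\binom{n+k}n .
\end{equation}
Every K-semistable Fano manifold $Y$ of dimension $n$ satisfies
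\begin{equation}\label{fano}
\dim H^0(Y,-\nu K_Y)\ \le\ \binom{n+\nu(n+1)}n=\dim H^0(\CP^n,-\nu K_{\CP^n})
\end{equation}
for all integers $\nu\ge1$.
\end{cor}

\rem The leading term of (\ref{fano}) as $\nu\to\infty$ is Fujita's inequality
$(-K_Y)^n\le(n+1)^n$. The argument is not circular, because \cite{KZ} was used
only for the case of equality in theorem~\ref{main}.

\pf The Bergman kernel $\la x|x\ra$ is the maximum of $|f(x)|^2$ over sections
of norm one. Apply corollary~\ref{tail} to $\vp=k^{-1}\ln|f|^2$ with $s=k$. This
gives the first bound, and integration over $X$ gives the second.

By a theorem of Li \cite{Li}, a K-semistable Fano manifold carries, for each
$\theta\in(0,1)$, a K\"ahler form $\om_\theta\in2\pi c_1(Y)$ with
$\Ric(\om_\theta)\ge\theta\om_\theta$. Then $\om=\theta\om_\theta/m$ satisfies
(\ref{ric}). The bundle $-\nu K_Y$ has a metric with curvature
$\nu\om_\theta=(\nu m/\theta)\,\om$. Use (\ref{dim}) and let
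$\theta\to1$.$\blob$

\medskip
Our last application uses only $X=\CP^n$. Let $\gamma$ be the Gaussian measure
on $\C^m$ with density $\pi^{-m}e^{-|z|^2}$. A balanced pseudoconvex domain is a
set $K=\{H<1\}$, where $H(\zeta z)=|\zeta|^2H(z)$ for $\zeta\in\C$ and $\ln H$ is
plurisubharmonic. An open convex set that is invariant under
$z\mapsto e^{i\theta}z$ is of this form, with $H$ the square of a seminorm. The
boundary of a convex set has measure zero, so closed convex sets are covered as
well.

\begin{cor}[\rm complex S-inequality]\label{gauss}
Let $K\ne\C^m$ be a balanced pseudoconvex domain, and let $P=\{|z_0|^2<a\}$ be
the cylinder with $\gamma(P)=\gamma(K)$. Then
\begin{equation}\label{Sineq}
\gamma(tK)\ge\gamma(tP)\quad\mbox{for }t\ge1,\qquad
\gamma(tK)\le\gamma(tP)\quad\mbox{for }0<t\le1 .
\end{equation}
\end{cor}

\rem Cut the hole $K$ out of the Gaussian density and normalize what remains.
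Then (\ref{Sineq}) says that every R\'enyi entropy of the resulting density is
at least that of the Gaussian. This is Lieb's original inequality \cite{L}, for
a density that is not a Husimi function.

\pf For $m=1$ the set $K$ is a disk, so let $m=n+1\ge2$. The function
$h=H/|z|^2$ lives on $\CP^n$, and $\ln h$ is $\om$-psh for the Fubini--Study
form. In polar coordinates, the set $\{|z|^2<R\}\setminus K$ has Lebesgue
measure $\pi^mG(R)/m!$, with $G$ as in (\ref{WG}). For $P$ the same holds with
$G_a$. Partial integration in $R$ gives, for $\lambda=t^2$,
\[
\gamma(tP)-\gamma(tK)=\frac{\lambda^{m+1}}{m!}
\int_0^\infty(G-G_a)(R)\,e^{-\lambda R}\,dR .
\]
The integral vanishes at $\lambda=1$. Take $R_*$ from lemma~\ref{cross}. If
$R_*=\infty$, then $G\equiv G_a$ and we are done. Otherwise the integral equals
\[
\int_0^\infty(G-G_a)(R)\,e^{-R}\,
\Big(e^{-(\lambda-1)R}-e^{-(\lambda-1)R_*}\Big)\,dR .
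\]
By lemma~\ref{cross}, the integrand is nonpositive for $\lambda\ge1$ and
nonnegative for $\lambda\le1$.$\blob$

\medskip
Theorem~\ref{main} is sharp over the whole class (\ref{ric}), but it does not
identify the best state on any manifold other than $\CP^n$. For the entropy on
flag manifolds this is done in \cite{HZ}. It would be interesting to know what
takes the place of the coherent states on a K\"ahler--Einstein manifold without
symmetries.

\end{document}
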